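\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}

\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\Ed}{\mathscr{E}^{\dagger}}
\newcommand{\Et}{\widetilde{\mathscr{E}}}
\newcommand{\Etd}{\widetilde{\mathscr{E}}^{\dagger}}
\newcommand{\Enr}{\mathscr{E}^{\mathrm{nr}}}
\newcommand{\cR}{\mathscr{R}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
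\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\wt}{\widetilde}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}
\title[Local monodromy of formal groups]
{An open image theorem for the local monodromy of formal groups in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a complete noetherian local domain of characteristic $p>0$ with algebraically closed residue field $k$, for instance $k[[t]]$, and let $X$ be a one-dimensional formal group of finite height over $R$. We prove that the Galois representation attached by Gross to the generic fibre of $X$ has open image in the group cut out by the endomorphisms of $X$ and by one determinant relation. No versality or algebraizability is assumed. In particular, if $X$ has height $h$ and is generically ordinary, its monodromy on the Tate module is open in $\GL_{h-1}(\Z_p)$. More generally, we determine the Lie algebra of the monodromy of every Barsotti-Tate group over $k[[t]]$ whose special fibre is simple up to isogeny.
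\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Let $k$ be an algebraically closed field of characteristic $p>0$. Igusa \cite{Ig} proved that an ordinary elliptic curve over $k((t))$ with supersingular reduction has open $p$-adic monodromy in $\Z_p^\times$. Gross \cite{Gr} took up the problem of determining the monodromy of an arbitrary one-dimensional formal group over $k[[t]]$. He computed its determinant, and treated the formal modules whose generic fibre has an \'etale part of relative height one. When the \'etale part is larger, Chai \cite{Ch} and Phillips \cite{Ph} studied the ramification filtration and proved irreducibility results for the Tate module. As far as we know, the image itself has not been determined in this case, even up to finite index. This contrasts with mixed characteristic, where the open image theorem for one-dimensional formal groups goes back to Serre \cite{Se}.

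Large monodromy is known for particular deformations. Strauch \cite{St} and Lau \cite{La} proved surjectivity on the $p$-rank strata of a universal deformation, and Achter and Norman \cite{AN} constructed deformations with large monodromy in a prescribed slope. Such results do not control the restriction to a given formal curve. For algebraic families over finite fields, Bhatnagar \cite{Bh} recently compared the images of the inertia and decomposition groups at an isoclinic point. In this paper we solve Gross's problem up to finite index, for every deformation over a complete local domain.

\subsection{}\label{setup} Let $R$ be a complete noetherian local domain of characteristic $p$ with residue field $k$. Let $K$ be its fraction field, $\Kb$ an algebraic closure of $K$, and $\Gamma=\Aut(\Kb/K)$. Let $X\neq 0$ be a Barsotti-Tate group over $R$. Writing $\End^0$ for $\End\otimes\,\Q$, we put
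\[
D=\End^0(X)\ \subset\ A=\End^0(X_{\Kb}).
\]
Choose a Barsotti-Tate group $Y$ over $k$ and a quasi-isogeny $\iota\colon Y_{\Kb}\ra X_{\Kb}$. The \emph{monodromy representation} of $X$ is the continuous homomorphism
\[
\rho\colon\Gamma\ra A^\times,\qquad \rho(\gamma)=\gamma(\iota)\circ\iota^{-1}.
\]
It has one component for each slope of $X_K$. The \'etale component is the usual action of $\Gamma$ on the rational Tate module $V_p(X)$. The image of $\rho$ commutes with $D$. If $D$ is simple with centre $E$, we put
\[
H=\{x\in A^\times\ ;\ x\text{ commutes with $D$ and }\det\nolimits_E(x)=1\}.
\]
Here $\det_E(x)\in E^\times$ is the determinant of $x$ on the rational Dieudonn\'e module of $X_{\Kb}$, which is free over $E\otimes_{\Z_p}W(\Kb)$.

\begin{thm}\label{thm-main}
Let $X$ be a connected Barsotti-Tate group of dimension one over $R$, so that $D$ is a division algebra. Then $\rho(\Gamma)$ is an open subgroup of $H$. In particular, the image of $\Gamma$ in $\Aut_D(V_p(X))$ is open.
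\end{thm}

For a formal $\cO_E$-module with endomorphism ring $\cO_E$, the group $H$ consists of the pairs $(b,m)\in B^\times\times\GL_d(E)$ with $\Nrd(b)\det(m)=1$. Here $d=\dim_EV_p(X)$, and $B$ is the division algebra of $E$-linear quasi-endomorphisms of the connected part of $X_{\Kb}$. Thus, up to finite index, Gross's determinant relation is the only constraint. Often no hypothesis on endomorphisms is needed.

\begin{cor}\label{cor-coprime}
In Theorem \ref{thm-main}, let $h$ be the height of $X$ and $g$ the height of the connected part of $X_K$. If $g$ and $h$ are coprime, for example if $X_K$ is ordinary, then the monodromy on the Tate module is open in $\GL_{h-g}(\Z_p)$.
\end{cor}

\subsection{} The proof applies in higher dimension. Let $\Delta$ be the centralizer of $D$ in $\End^0(X_k)$. We call $X$ \emph{anisotropic} if $\Delta$ is a division algebra. This holds whenever $X_k$ is simple up to isogeny. We will see that for anisotropic $X$ the algebra $D$ is simple and has the same centre $E$ as $\Delta$.

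\begin{thm}\label{thm-general}
Let $X$ be anisotropic. Assume that $X_K$ has at most two slopes, or that the degree $\sqrt{[\Delta:E]}$ of $\Delta$ is a prime power. Then $\rho(\Gamma)$ is an open subgroup of $H$.
\end{thm}

Over $k[[t]]$ we determine the Lie algebra of $\rho(\Gamma)$ for every anisotropic $X$ (Theorem \ref{thm-trait}). The only obstruction to openness in $H$ is a tensor decomposition, and it does occur (Remark \ref{rem-example}). We obtain no bound for the index, and we do not treat formal modules over local fields of characteristic $p$.

\subsection{} The proof has three steps. First, a Lie algebra $\fg$ attached to the Dieudonn\'e module of $X$ controls the commutator subalgebra of $\Lie\rho(\Gamma)$. This is a local form of the parabolicity theorem. The argument comes from de Jong \cite{dJ2}, Tsuzuki \cite{Ts} and D'Addezio \cite{DA} (see also \cite{Bh}), and we claim no novelty for it. Second, we compute $\fg$ by specializing it into $\Delta$, where Lie subalgebras are scarce.

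The third step concerns the centre. Here Zariski density is not enough, since a compact Zariski dense subgroup of a torus need not be open. We construct a derivation which measures the failure of a series to be overconvergent, and use it to differentiate a hypothetical $\Z_p$-linear relation between characters. The growth estimate it needs is of the type studied by Kramer-Miller \cite{KM}. The construction is analogous to Bony's paralinearization \cite{By}.

\subsection{} Section 2 collects the facts on $(\varphi,\nabla)$-modules that we use, and Section 3 those on division algebras. We compute $\fg$ in Section 4 and construct the derivation in Section 5. Section 6 treats the case $R=k[[t]]$. The general case is deduced from it in Section 7.

\subsection{Notations} We put $W=W(k)$ and $K_0=W[1/p]$, and denote by $\sigma$ the Frobenius and by $|\cdot|$ the absolute value with $|p|=p^{-1}$. For an associative algebra $B$, we write $[B,B]$ for the span of the commutators. In Sections 2 to 6 we take $R=k[[t]]$, and $v$ is the valuation of $\Kb$ with $v(t)=1$.

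\section{Review of $(\varphi,\nabla)$-modules}

\subsection{}\label{rings} Put $\cO=W[[t]][1/p]$; it is a principal ideal domain. Let $\cE$ be the field of series $\sum_{i\in\Z}c_it^i$ with $c_i\in K_0$ bounded and $c_i\ra0$ as $i\ra-\infty$. Let $\Ed\subset\cE$ be the subfield on which this decay is exponential. Let $\cR\supset\Ed$ be the Robba ring, and $\cR^+\subset\cR$ the ring of analytic functions on the open unit disc. We have $\cR^\times=(\Ed)^\times$ and $\cR^+\cap\Ed=\cO$. These rings carry the Frobenius with $\sigma(t)=t^p$ and the derivation $\partial=t\,d/dt$. We embed $\cE$ into $\Et=W(\Kb)[1/p]$ by $t\mapsto[t]$. Let $\Etd\subset\Et$ be the subfield of the elements $\sum p^n[x_n]$ for which $v(x_n)/n$ is bounded below for $n\geq1$.

A \emph{$(\varphi,\nabla)$-module} over $\cO$, $\Ed$ or $\cE$ is a finite free module with a connection and a horizontal $\sigma$-linear map $\varphi$ whose linearization is bijective. We write $\nabla$ for the action of $\partial$, so that $\nabla\varphi=p\varphi\nabla$. A \emph{subobject} is a $(\varphi,\nabla)$-submodule. The scalar extensions of $N$ to $\Ed$, $\cE$ and $\Et$ are denoted by $N^\dagger$, $N_\cE$ and $\wt N$.

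By the theorem of Dieudonn\'e and Manin, $\wt N=\bigoplus_\mu\wt N_\mu$ with $\wt N_\mu$ isoclinic of slope $\mu$. The $\mu$ that occur are the \emph{slopes} of $N$. The partial sums $\wt N_{\leq\mu}$ and $\wt N_{<\mu}$ come from subobjects $N_{\leq\mu}$ and $N_{<\mu}$ of $N_\cE$. The functor $N\mapsto\wt N^{\varphi=1}$ is an equivalence from $(\varphi,\nabla)$-modules of slope $0$ over $\cE$ to $p$-adic representations of $\Gamma$. For such $N$ we have $\wt N^{\varphi=1}\subset N\otimes\Enr$, where $\Enr\subset\Et$ is the completed maximal unramified extension of $\cE$, and $(\Enr)^\Gamma=\cE$. See \cite{Fo,Ka,Ke2} for these facts.

\begin{prop}[{\cite[5.5 and 8.1]{dJ2}; see also \cite[\S2 and \S4]{Ke}}]\label{prop-dJ}\

\emph{(i)} The fields $\cE$ and $\Etd$ are linearly disjoint over $\Ed$.

\emph{(ii)} Let $N$ be a $(\varphi,\nabla)$-module over $\Ed$ with slopes $\mu_0\geq\dots\geq\mu_m$, counted with multiplicity. For a sufficiently divisible $s\geq1$, the space $N\otimes\Etd$ has a basis $y_0,\dots,y_m$ such that
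\[
\varphi^sy_i=p^{s\mu_i}y_i+\sum_{j<i}c_{ij}y_j,\qquad c_{ij}\in\Etd,
\]
with $c_{ij}=0$ whenever $\mu_i=\mu_0$.
\end{prop}

The next lemma is essentially \cite[8.2]{dJ2}.

\begin{lemma}\label{lemma-hull}
Let $N$ be a $(\varphi,\nabla)$-module over $\Ed$, and $L=\cE z$ a subobject of rank one of $N_\cE$. Let $N'\subset N$ be the smallest subspace with $L\subset N'_\cE$. Then:

\emph{(i)} $N'$ is a subobject of $N$;

\emph{(ii)} no non-zero element of $N'^\vee\otimes\Etd$ vanishes on $z$;

\emph{(iii)} $\wt L$ is the summand of $\wt{N'}$ of lowest slope.
\end{lemma}

\begin{proof}
Write $z=\sum z_ie_i$ in a basis of $N'$. By minimality, the $z_i\in\cE$ are linearly independent over $\Ed$. So (ii) follows from \ref{prop-dJ}(i). Since $z$ is a multiple of $\varphi z$, the space $N'$ lies in the span of the $\varphi e_i$, hence equals it. Since $\nabla z\in L$, we have $\sum z_i\nabla e_i\equiv0$ modulo $N'_\cE$, hence $\nabla e_i\in N'$. This proves (i).

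Apply \ref{prop-dJ}(ii) to $N'^\vee$. As $y_0(z)\neq0$, the slope of $L$ is $-\mu_0$, the lowest slope of $N'$. If we had $\mu_1=\mu_0$, then $y_1(z)/y_0(z)$ would be fixed by $\sigma^s$ and would lie in $K_0$, contrary to (ii). This proves (iii).
\end{proof}

\subsection{} Let $T$ be a $(\varphi,\nabla)$-module over $\cO$, and put $T(0)=T/tT$. By Dwork's trick \cite[6.3]{dJ2}, there is a unique horizontal isomorphism
\begin{equation}\label{dwork}
T\otimes_{\cO}\cR^+\simeq T(0)\otimes_{K_0}\cR^+
\end{equation}
which is the identity at $t=0$. It is compatible with $\varphi$, morphisms and tensor operations.

\begin{lemma}\label{lemma-extend}
Let $N$ be a subobject of $T^\dagger$.

\emph{(i)} $N^+=N\cap T$ is a subobject and an $\cO$-module direct summand of $T$, and it spans $N$.

\emph{(ii)} If all slopes of $N$ are $0$, then $N^+$ has a basis fixed by $\varphi$ and killed by $\nabla$.
\end{lemma}

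\begin{proof}
(i) Let $n=\dim N$, and let $z$ generate $\bigwedge^nN$. The coordinates of $z$ in a horizontal basis of $\bigwedge^nT\otimes\cR$ satisfy one and the same homogeneous linear differential equation of order one. So their ratios are constant, and $z=fz'$ with $f\in\cR$ and $z'\in\bigwedge^nT\otimes\cR^+$. The coordinates of $z$ generate the unit ideal, so $f\in\cR^\times\subset\Ed$. Hence $z'$ has coordinates in $\cR^+\cap\Ed=\cO$ with respect to a basis of $\bigwedge^nT$. Thus $N$ is defined over the fraction field of $\cO$, and $N^+$ is a direct summand spanning $N$. It is stable under $\varphi$ and the connection. The determinants of $\varphi$ on $N^+$ and $T/N^+$ are units, because their product is.

(ii) Choose a lattice in $N_\cE$ on which the linearization of $\varphi$ is bijective, and let $\Lambda$ be its intersection with $N^+$. This is a finite $W[[t]]$-module without $t$-torsion, and $\Lambda/t\Lambda$ has no $p$-torsion. So $\Lambda$ is free. The determinant of $\varphi$ on $\Lambda$ is a unit of $\cO$ of absolute value $1$, hence a unit of $W[[t]]$. Since $k$ is algebraically closed, $\Lambda/t\Lambda$ has a basis fixed by $\varphi$. Iterating $\varphi$ on a lift gives a fixed basis $(e_i)$ of $\Lambda$. Finally $\nabla e_i=p\varphi(\nabla e_i)$ forces $\nabla e_i=0$.
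\end{proof}

\subsection{}\label{fibre} By (i), every subquotient $N$ of $T^\dagger$ extends to $\cO$. It therefore has a \emph{special fibre} $N(0)$, with $N\otimes\cR\simeq N(0)\otimes\cR$. Kernels, centralizers and generated subalgebras commute with passing to the special fibre, and an inclusion between subobjects can be checked there. Indeed, all of this can be verified after tensoring with $\cR$.

\section{Lemmas on $p$-adic Division Algebras}

In this section, $\Delta$ is any finite-dimensional division algebra over $\Q_p$. We use that index and exponent agree in the Brauer group of a $p$-adic field.

\begin{lemma}\label{lemma-div-1}
Every Lie subalgebra $\fj$ of $\Delta$ over $\Q_p$ is reductive. If $\fj$ is simple and $B$ is the $\Q_p$-subalgebra it generates, then $\fj=[B,B]$.
\end{lemma}

\begin{proof}
The ideal $[\fj,\mathrm{rad}(\fj)]$ acts nilpotently in every representation. It is therefore zero, which proves the first assertion.

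Let $\fj$ be simple, hence absolutely simple over a finite extension $F$ of $\Q_p$. It has no non-zero nilpotent element, so the corresponding simply connected $F$-group is anisotropic. By Kneser's theorem \cite[Theorem 6.5]{PR}, this group is $\SL_1(C)$ for a central division $F$-algebra $C$, of degree $n\geq2$ say.

Let $E'$ be the centre of the division algebra $B$, and $m$ its degree. The inclusion of $\fj$ integrates to a homomorphism of $E'$-groups
\[
(\mathrm{Res}_{F/\Q_p}\SL_1(C))_{E'}\ra\GL_1(B).
\]
Over $\overline{\Q}_p$, it is a non-trivial irreducible representation of $\SL_n^{[F:\Q_p]}$ of dimension $m$. By Tits \cite[3.3 and 3.5]{Ti}, the Brauer class attached to a Galois-invariant irreducible representation depends only on the central character, and does so multiplicatively. So the class of $B$ is killed by $n$, and $m$ divides $n$.

A non-trivial representation of $\SL_n$ has dimension at least $n$, with equality only for the standard representation and its dual. Our representation is thus the standard representation of one factor, or its dual. It follows that $B$ is isomorphic, compatibly with $\fj$, to the $\Q_p$-algebra generated by $[C,C]$ in $C$ or in $C^{\mathrm{op}}$. This is the whole algebra, and the lemma follows.
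\end{proof}

\begin{lemma}\label{lemma-div-2}
Let $B_1,\dots,B_r$ be pairwise commuting subalgebras which generate $\Delta$. Then their centres lie in the centre $E$ of $\Delta$. Their degrees are pairwise coprime, and the degree of $\Delta$ is their product.
\end{lemma}

\begin{proof}
The centre $E_i$ of $B_i$ commutes with every $B_j$, so lies in $E$. The tensor product over $E$ of the algebras $B_i\otimes_{E_i}E$ is simple and maps onto $\Delta$, so it is isomorphic to $\Delta$. Its exponent divides the least common multiple of the degrees, while its index is their product.
\end{proof}

\section{The Monodromy Lie Algebra over a Complete Trait}

\subsection{} Let $X$ be a Barsotti-Tate group over $k[[t]]$. Let $M$ be the dual of its contravariant Dieudonn\'e module, with $p$ inverted. It is a $(\varphi,\nabla)$-module over $\cO$. The Dieudonn\'e functor is fully faithful over $k[[t]]$ \cite{dJ1} and over perfect fields, so
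\[
D=\End_{\varphi,\nabla}(M),\qquad\End^0(X_k)=\End_\varphi(M(0)),\qquad A=\End_\varphi(\wt M).
\]
Let $\fh\subset A$ be the Lie algebra of the compact $p$-adic Lie group $\rho(\Gamma)$. Let $\nu\in A$ be the operator which acts on each $\wt M_\mu$ by $\mu$.

A \emph{tensor construction} is a finite direct sum of modules $M^{\otimes a}\otimes(M^\vee)^{\otimes b}$, all with the same value of $a-b$. The Lie algebra $\End(M)$ acts on it. Let $\fs\subset\End(M^\dagger)$ be the Lie subalgebra preserving every subobject $N\subset T^\dagger$ of every tensor construction $T$. It contains the scalars. It is a subobject, being the intersection of the kernels of the morphisms $\End(M^\dagger)\ra\Hom(N,T^\dagger/N)$. It commutes with $D$, because it preserves the graphs of the elements of $D$. We put
\[
\fg=[\fs,\fs],\qquad\fl=\wt\fg^{\,\varphi=1}\subset A,
\]
so that $\fl\otimes_{\Q_p}\Et=\wt\fg_0$.

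\begin{prop}\label{prop-parabolic}
\emph{(i)} The Lie algebra $\wt\fs$ contains $\nu$ and $\fh$.

\emph{(ii)} If $T$ is a tensor construction and $S$ is a subobject of $T_\cE$, then $\wt\fs_{\leq0}$ preserves $\wt S$.

\emph{(iii)} We have $[\fl,\fl]\subset\fh$.
\end{prop}

\begin{proof}
(i) On $\wt T_\mu$ the operator $\nu$ acts by $\mu$, so it preserves all $\varphi$-submodules. Let $N\subset T^\dagger$ be a subobject. The $\varphi$-module $\iota^{-1}(\wt N)$ is defined over $K_0$, since isocrystals over $k$ and over $\Kb$ form equivalent categories. So both $\wt N$ and $\iota^{-1}(\wt N)$ are stable under $\Gamma$. Hence $\rho(\Gamma)$ preserves $\wt N$, and so does $\fh$.

(ii) Let $n=\dim S$, and apply \ref{lemma-hull} to $L=\bigwedge^nS\subset\bigwedge^nT_\cE$. An element of $\wt\fs_{\leq0}$ preserves $\wt{N'}$ and does not increase slopes. So it preserves $\wt L$, and therefore $\wt S$.

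(iii) Put $U=\End(M)_{\leq0}/\End(M)_{<0}$. The associated representation of $\Gamma$ is $A$, with the action $\Ad\rho$. Let $\mathbf G\subset\GL(A)$ be the Zariski closure of its image. By Chevalley's theorem, $\mathbf G$ is the stabilizer of a line in a representation built from $A$ by sums, duals and tensor products. This line corresponds to a subobject of the same construction applied to $U$, which is a subquotient of some $T_\cE$. By (ii) the line is stable under $\fl$, so $\ad\fl\subset\Lie\mathbf G$.

Now $\Lie\mathbf G$ is the algebraic hull of $\ad\fh$, and has the same derived algebra \cite[7.9]{Bo}. Thus $\ad[\fl,\fl]\subset\ad[\fh,\fh]$. As $A$ is semisimple, $\ad$ is injective on $[A,A]$, and (iii) follows.
\end{proof}

\begin{prop}\label{prop-structure}
Assume that $X$ is anisotropic.

\emph{(i)} The algebra $D$ is simple, with the same centre $E$ as $\Delta$, and
\[
\fg=\{x\in\fs\ ;\ \tr(ex)=0\text{ for all }e\in E\}.
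\]

\emph{(ii)} There are $r\geq0$ and pairwise commuting subalgebras $\cB_1,\dots,\cB_r$ of $\End(M^\dagger)$, each of them a subobject, such that
\[
\fg=\bigoplus_{i=1}^r[\cB_i,\cB_i].
\]
We have $\cB_i(0)=B_i\otimes_{\Q_p}K_0$, where the $B_i$ are division algebras which generate $\Delta$. Their degrees $n_i\geq2$ are pairwise coprime. If $E_i\subset E$ is the centre of $B_i$, then $\cB_i$ is an Azumaya algebra of degree $n_i$ over $E_i\otimes_{\Q_p}\Ed$.

\emph{(iii)} We have $\nu=\mu+\nu_1+\dots+\nu_r$ with $\mu\in\Q$ and $0\neq\nu_i\in[\wt\cB_i,\wt\cB_i]$.
\end{prop}

\begin{proof}
The slope projectors of $X_k$ lie in $\Delta$, so $X_k$ is isoclinic. Hence $\End^0(X_k)$ is central simple over $\Q_p$, and every $\varphi$-stable subspace of $\End(M(0))$ is spanned by elements of $\End^0(X_k)$. In particular $\fs(0)=\fj\otimes K_0$ for a Lie subalgebra $\fj$ of $\Delta$. By \ref{lemma-div-1}, we can write $\fj=\mathfrak z\oplus\fj_1\oplus\dots\oplus\fj_r$ with $\mathfrak z$ central and the $\fj_i$ simple. We will use the following consequence of \ref{lemma-extend}(ii):
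\begin{equation}\label{constant}
\text{a subobject of $\End(M^\dagger)$ which commutes with $\nu$ lies in $D\otimes\Ed$.}
\end{equation}

By \eqref{constant}, the centralizer of $\fs$ is $D\otimes\Ed$. So $D$ is the centralizer in $\End^0(X_k)$ of the division algebra generated by $\fj$. By the double centralizer theorem, this division algebra is $\Delta$, and $D$ is simple with the same centre $E$. Thus $\mathfrak z\subset E$ and $\fs=(\mathfrak z\otimes\Ed)\oplus\fg$. The forms $x\mapsto\tr(ex)$ vanish on $\fg$ and separate the elements of $E\otimes\Ed$. This proves (i).

Let $\mu$ be the average of the slopes of $M$. Since $\sigma$ permutes the factors of $E\otimes\Et$ transitively, each slope summand of $\wt M$ is free over this ring. Hence $\tr(e(\nu-\mu))=0$ for $e\in E$, that is, $\nu-\mu\in\wt\fg$. By \eqref{constant} again, the centralizer of $\fg$ is $D\otimes\Ed$. So the $\fj_i$ already generate $\Delta$.

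The endomorphisms of the $\fg$-module $\fg$ form a subobject of $\End(\fg)$. It commutes with $\ad\nu$, so it has slope $0$. By \ref{lemma-extend}(ii), the projectors onto the $\fj_i$ lift to endomorphisms of the object $\fg$. Thus $\fg=\bigoplus\fg_i$, where $\fg_i$ is an ideal and a subobject with $\fg_i(0)=\fj_i\otimes K_0$. Let $\cB_i$ and $B_i$ be the algebras generated by $\fg_i$ and $\fj_i$. Then (ii) follows from \ref{fibre}, \ref{lemma-div-1} and \ref{lemma-div-2}.

Finally, let $\nu_i$ be the component of $\nu-\mu$ in $\wt\fg_i$. If $\nu_i=0$, then $\fg_i\subset D\otimes\Ed$ by \eqref{constant}. So $\fg_i$ would commute with itself, which is absurd.
\end{proof}

\subsection{}\label{flags} We keep these assumptions, and let $\Omega$ be an algebraic closure of $\Et$. Write
\[
\cB_i\otimes\Omega=\prod_{\tau\colon E_i\ra\Omega}\End(V_{i\tau}),\qquad\text{so that}\qquad\fg\otimes\Omega=\bigoplus_{i,\tau}\mathfrak{sl}(V_{i\tau}).
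\]
On $V_{i\tau}$, the element $\nu_i$ is semisimple and has trace zero, and the differences of its eigenvalues are rational. So its eigenvalues are rational. Its reduced characteristic polynomial is fixed by $\sigma$, hence has coefficients in $E_i$, hence in $\Q$. It is therefore independent of $\tau$. Let
\[
V_{i\tau}=V_{i\tau}^1\oplus\dots\oplus V_{i\tau}^{s_i},\qquad s_i\geq2,
\]
be the decomposition into eigenspaces, in increasing order of the eigenvalues. Then $\fl\otimes\Omega$ is the block diagonal part of $\fg\otimes\Omega$, and $\fg_{<0}\otimes\Omega$ consists of the operators which strictly lower the upper index. The module $M\otimes\Omega$ contains a tensor product $\bigotimes_iV_{i\tau_i}$, on which $\nu$ has at least $r+1$ eigenvalues. Hence
\begin{equation}\label{number-slopes}
\text{$X_K$ has at least $r+1$ slopes.}
\end{equation}

For $1\leq j<s_i$, consider the right ideal
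\[
S_{ij}=(\cB_{i,<0})^{s_i-j}\cdot\cB_{i,\cE}.
\]
It is a subobject of $\cB_{i,\cE}$, and $S_{ij}\otimes\Omega=\prod_\tau\Hom(V_{i\tau},V_{i\tau}^{\leq j})$. For $x\in\fg\otimes\Omega$, the operator $\ad x$ preserves it if and only if $x$ preserves every $V_{i\tau}^{\leq j}$. In that case, for $b\in E_i$,
\begin{equation}\label{trace}
\tr(b\ad x\mid S_{ij}\otimes\Omega)=n_i\sum_\tau\tau(b)\tr(x\mid V_{i\tau}^{\leq j}).
\end{equation}
For $x\in\fl$ the left side is fixed by $\sigma$, so it lies in $\Q_p$. The partial traces on the right form a basis of the dual of $(\fl/[\fl,\fl])\otimes\Omega$. Consequently every linear form $\fl/[\fl,\fl]\ra\Q_p$ can be written uniquely as
\begin{equation}\label{form}
x\longmapsto\sum_{i,j}\tr(b_{ij}\ad x\mid\wt S_{ij}),\qquad b_{ij}\in E_i.
\end{equation}

\section{A Derivation on Series of Polynomial Decay}

\subsection{} For $x=\sum p^n[x_n]\in\Et$ and a real number $u>0$, we put
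\[
|x|_u=\sup\{p^{-n}\ ;\ v(x_n)\leq-u\},
\]
with $\sup\emptyset=0$. By the homogeneity of the Witt polynomials, $|\cdot|_u$ is an ultrametric seminorm bounded by $|\cdot|$, and
\begin{equation}\label{tail}
|\sigma x|_{pu}=|x|_u,\qquad|xy|_{u+u'}\leq\max\bigl(|x|_u|y|,\ |x||y|_{u'}\bigr).
\end{equation}
As $u\ra\infty$, the number $|x|_u$ decreases to $0$. It does so exponentially if and only if $x\in\Etd$. For $f=\sum c_it^i\in\cE$, we put $f_{[u]}=\sum_{i\leq-u}c_it^i$. Then $|f-f_{[u]}|_u=0$, and looking at the first non-zero Witt coordinate of $f_{[u]}$ gives
\[
|f|_u=|f_{[u]}|=\sup_{i\leq-u}|c_i|.
\]

Fix a rational number $\lambda>0$. Let $\wt\cA_\lambda$ (resp.\ $\wt\cA^\circ_\lambda$) be the set of $x\in\Et$ such that $u^\lambda|x|_u$ is bounded (resp.\ tends to $0$) as $u\ra\infty$. We put $\cA_\lambda=\cE\cap\wt\cA_\lambda$ and $\cA_\lambda^\circ=\cE\cap\wt\cA^\circ_\lambda$.

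\begin{lemma}\label{lemma-field}
\emph{(i)} The sets $\wt\cA_\lambda$ and $\wt\cA^\circ_\lambda$ are $\sigma$-stable fields containing $\Etd$. If $y\in\wt\cA_\lambda$ and $|y|<1$, the series $\log(1+y)$ converges in $\wt\cA_\lambda$ for the norm $x\mapsto\max(|x|,\sup_uu^\lambda|x|_u)$.

\emph{(ii)} If $c\in\cE$ and $\sigma c-c\in\cA_\lambda$, then $c\in\cA_\lambda$.
\end{lemma}

\begin{proof}
(i) By \eqref{tail}, both sets are $\sigma$-stable rings, and $|y^n|_u\leq|y|^{n-1}|y|_{u/n}$. Both are complete for the given norm, and the norm of $y^n$ is $O(n^\lambda|y|^{n-1})$. So the series for $\log(1+y)$ and $(1+y)^{-1}$ converge when $|y|<1$. Every non-zero element has the form $p^n[x_n](1+y)$ with $|y|<1$, and $p^n[x_n]$ is a unit of $\Etd$. Hence both rings are fields.

(ii) Put $f=\sigma c-c$. Then $|c|_u=|\sigma c|_{pu}\leq\max(|c|_{pu},|f|_{pu})$. Iterating, and using $|c|_{p^nu}\ra0$, we get $|c|_u\leq|f|_{pu}$.
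\end{proof}

\begin{prop}\label{prop-growth}
Let $N$ be a $(\varphi,\nabla)$-module over $\Ed$, and $S$ a subobject of $N_\cE$ which is not defined over $\Ed$. There is a rational $\lambda>0$ such that the subspace $S$ is defined over $\cA_\lambda$ but not over $\cA^\circ_\lambda$.
\end{prop}

\begin{proof}
Apply \ref{lemma-hull} to the line $\det S=\cE z$. The resulting module $N'$ has rank at least $2$. Take a basis $y_0,\dots,y_m$ of $N'^\vee\otimes\Etd$ as in \ref{prop-dJ}(ii), and put
\[
q=p^s,\qquad\lambda=\mu_0-\mu_1>0,\qquad\xi_i=y_i(z)/y_0(z).
\]
Over $\Etd$, the $\xi_i$ generate the same field as the ratios of the Pl\"ucker coordinates of $S$. So it suffices to show that all $\xi_i$ lie in $\wt\cA_\lambda$, and that $\xi_1\notin\wt\cA_\lambda^\circ$. Since $\varphi^sz$ is a multiple of $z$, we have
\begin{equation}\label{recursion}
\xi_i=q^{\mu_0-\mu_i}\sigma^s(\xi_i)+g_i,\qquad g_i\in\sum_{j<i}\Etd\xi_j.
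\end{equation}
Put $F_i(u)=u^\lambda|\xi_i|_u$ and $G_i(u)=u^\lambda|g_i|_u$. For $i\geq1$ we get
\[
F_i(qu)\leq\max(F_i(u),G_i(qu)).
\]
By induction on $i$, the function $G_i$ is bounded, and hence so is $F_i$.

For $i=1$, equation \eqref{recursion} also gives $F_1(u)\leq\max(F_1(qu),G_1(qu))$. If $F_1$ tended to $0$, we would have $F_1(u)\leq\sup_{n\geq1}G_1(q^nu)$. This bound decays exponentially, because $g_1\in\Etd$. Then $\xi_1\in\Etd$, and the form $y_1-\xi_1y_0$ would contradict \ref{lemma-hull}(ii).
\end{proof}

\subsection{}\label{defn-T} Consider the $\cE$-vector space of the families $y=(y_u)_{u>0}$ in $\cE$ such that $|y_u|=O(u^{-\lambda})$ as $u\ra\infty$. We equip it with the ultrametric seminorm
\[
\|y\|=\lim_{\theta\ra1^-}\ \limsup_{u\ra\infty}\ u^\lambda|y_u|_{\theta u}.
\]
The limit exists by monotonicity in $\theta$. We claim that $\|ay\|=|a|\,\|y\|$ for $a\in\cE$. If $a$ has only finitely many negative exponents and $\theta<\theta'<1$, then $|ay_u|_{\theta'u}\leq|a||y_u|_{\theta u}$ for large $u$. So $\|ay\|\leq|a|\,\|y\|$. Such $a$ are dense in $\cE$ and $u^\lambda|y_u|$ is bounded for large $u$, so the inequality holds for all $a$. Applying it to $a^{-1}$ proves the claim.

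Let $\cT_\lambda$ be the quotient by the families of seminorm $0$. It is a normed $\cE$-vector space. It carries the operators
\[
(\sigma y)_u=\sigma(y_{u/p}),\qquad(\partial y)_u=\partial(y_u).
\]
The first is $\sigma$-linear and multiplies the norm by $p^\lambda$. The second satisfies the Leibniz rule. For $0\leq c<p^n$, the elements of $t^c\sigma^n(\cE)$ involve only exponents congruent to $c$ modulo $p^n$. Therefore
\begin{equation}\label{orthogonal}
\Bigl\|\sum_{0\leq c<p^n}t^c\sigma^n(y^{(c)})\Bigr\|=p^{n\lambda}\max_c\|y^{(c)}\|\qquad\text{for all }y^{(c)}\in\cT_\lambda.
\end{equation}

\begin{prop}\label{prop-delta}
The map $\delta\colon\cA_\lambda\ra\cT_\lambda$ given by $\delta f=(f_{[u/4]})_{u>0}$ is a derivation with kernel $\cA^\circ_\lambda$; in particular, it is $\Ed$-linear. It commutes with $\sigma$ and $\partial$. If $f\in\cA_\lambda$ and $|f-1|<1$, then $\delta(\log f)=f^{-1}\delta f$.
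\end{prop}

\begin{proof}
Clearly $\delta$ is additive and commutes with $\sigma$ and $\partial$. We have $\|\delta f\|=\limsup u^\lambda|f|_u$, which gives the kernel. Let $f,g\in\cA_\lambda$, and put $f_1=f_{[u/4]}$ and $g_1=g_{[u/4]}$. Then
\[
fg-fg_1-gf_1=(f-f_1)(g-g_1)-f_1g_1.
\]
The series $(f-f_1)(g-g_1)$ and $fg-(fg)_{[u/4]}$ involve only exponents greater than $-u/2$. Hence, for $1/2<\theta<1$,
\[
|(fg)_{[u/4]}-fg_1-gf_1|_{\theta u}\leq|f_1g_1|=O(u^{-2\lambda}).
\]
So $\delta(fg)=f\delta g+g\delta f$. Finally, $\delta$ is continuous for the norm of \ref{lemma-field}(i), so the logarithmic series can be differentiated term by term.
\end{proof}

\begin{lemma}\label{lemma-pure}
Let $Q$ be a $(\varphi,\nabla)$-module over $\cE$. Let $w\in\cT_\lambda\otimes_\cE Q$ be a non-zero element which is fixed by $\sigma\otimes\varphi$ and killed by $\partial\otimes1+1\otimes\nabla$. Then the smallest subspace $Q'\subset Q$ with $w\in\cT_\lambda\otimes Q'$ is a subobject, isoclinic of slope $\lambda$.
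\end{lemma}

\begin{proof}
Write $w=\sum y_i\otimes e_i$, where $(e_i)$ is a basis of $Q'$ and the $y_i$ are linearly independent. As in \ref{lemma-hull}(i), the space $Q'$ is a subobject. Write $\varphi^ne_i=\sum_j\Phi^{(n)}_{ij}e_j$. The invariance of $w$ means that $y_j=\sum_i\Phi^{(n)}_{ij}\sigma^ny_i$.

We write $\asymp$ for equality up to positive factors bounded independently of $n$ and of the vectors involved. Since $\cE$ is complete, $\|\sum a_iy_i\|\asymp\max|a_i|$. Every $a\in\cE$ can be written $\sum_{0\leq c<p^n}t^c\sigma^n(a^{(c)})$ with $|a|=\max|a^{(c)}|$. So \eqref{orthogonal} gives $\|\sum a_i\sigma^ny_i\|\asymp p^{n\lambda}\max|a_i|$. For a column vector $b$ over $\cE$, we obtain
\[
|b|\asymp\Bigl\|\sum_jb_jy_j\Bigr\|=\Bigl\|\sum_i(\Phi^{(n)}b)_i\,\sigma^ny_i\Bigr\|\asymp p^{n\lambda}|\Phi^{(n)}b|.
\]
Thus $\Phi^{(n)}$ has norm $O(p^{-n\lambda})$ and its inverse has norm $O(p^{n\lambda})$. All slopes of $Q'$ are therefore equal to $\lambda$.
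\end{proof}

\section{Proof of Theorem \ref{thm-general} over a Complete Trait}

We begin with the determinant relation, which is due to Gross \cite{Gr} for formal modules over a trait. We state it for any $R$ as in \ref{setup}.

\begin{lemma}\label{lemma-det}
Let $X$ be a Barsotti-Tate group over $R$, and $E\subset D$ a subfield containing $\Q_p$. Then $\det_E\circ\rho=1$.
\end{lemma}

\begin{proof}
Over the perfection $R'$ of $R$, form the top exterior power over $E\otimes W(R')$ of the isocrystal of $X$. At each geometric point it has rank one relative to $E$, so it is isoclinic. Its slope depends only on $[E:\Q_p]$ and $\dim X$. An isocrystal with constant Newton polygon over a perfect ring is the twist of a constant one by a pro-\'etale torsor under its automorphism group \cite[Theorem I.2.1]{FS}. As $R'$ is strictly henselian, this torsor is trivial. Its monodromy at the generic point is $\det_E\circ\rho$.
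\end{proof}

\begin{thm}\label{thm-trait}
Let $X$ be an anisotropic Barsotti-Tate group over $k[[t]]$, and let $\cB_1,\dots,\cB_r$ be as in \ref{prop-structure}. Then
\[
\Lie\rho(\Gamma)=\fl=\bigoplus_{i=1}^r\,[\wt\cB_i,\wt\cB_i]^{\varphi=1}.
\]
The group $\rho(\Gamma)$ is open in $H$ if and only if $r\leq1$. This is the case if $X_K$ has at most two slopes, or if the degree of $\Delta$ is a prime power.
\end{thm}

The essential point is the following.

\begin{lemma}\label{lemma-key}
No non-zero linear form on $\fl/[\fl,\fl]$ vanishes on the image of $\fh$.
\end{lemma}

The statement makes sense because $\fh\subset\fl$, by \ref{prop-parabolic}(i), \ref{prop-structure}(i) and \ref{lemma-det}. We first deduce the theorem from it.

\begin{proof}[Proof of \ref{thm-trait}]
We have $[\fl,\fl]\subset\fh\subset\fl$ by \ref{prop-parabolic}(iii), so $\fh=\fl$ by the lemma. If $r=0$, then $\Delta=\Q_p$ and $H$ is finite. If $r=1$, then $B_1=\Delta$, so $\cB_1=\End_D(M^\dagger)$ and $\fl=\Lie H$.

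In general, $\fl$ and $\Lie H$ are forms of the centralizers of $\nu$ in $\fg$ and in the derived algebra of $\End_D(M^\dagger)$. Their absolute ranks are $\sum_i(n_i-1)[E_i:\Q_p]$ and $(\prod_in_i-1)[E:\Q_p]$. The first is smaller when $r\geq2$. The last assertion follows from \eqref{number-slopes} and \ref{lemma-div-2}.
\end{proof}

\subsection{Proof of Lemma \ref{lemma-key}} Suppose that a non-zero form \eqref{form} vanishes on $\fh$. Let $J$ be the set of pairs $(i,j)$ with $b_{ij}\neq0$, and put
\[
Z=\prod_{(i,j)\in J}E_i,\qquad b=(b_{ij})\in Z,\qquad N=\bigoplus_{(i,j)\in J}\cB_i,\qquad S=\bigoplus_{(i,j)\in J}S_{ij}\subset N_\cE.
\]
Let $\beta\colon Z\ra\Q_p$ be the form $x\mapsto\Tr(bx)$; we use the same letter for its scalar extensions. Let $\fp\subset\fg_\cE$ be the stabilizer of $S$. Our form is the restriction to $\fl$ of
\[
a(x)=\tr(b\ad x\mid S),\qquad x\in\fp.
\]

Since $\fp\neq\fg_\cE$, the definition of $\fs$ shows that $S$ is not defined over $\Ed$. We take $\lambda$ as in \ref{prop-growth}, and write $\cA=\cA_\lambda$ and $\cT=\cT_\lambda$. Let $L$ be the determinant of $S$ over $Z\otimes\cE$, formed factor by factor. It is a subobject of $P_\cE$, where $P$ is the corresponding exterior power of $N$ over $Z\otimes\Ed$. Choose a generator $z\in P\otimes\cA$ of $L$ over $Z\otimes\cE$. Then $\varphi z=\alpha z$ and $\nabla z=\omega z$, with $\alpha\in(Z\otimes\cA)^\times$ and $\omega\in Z\otimes\cA$. The relation $\nabla\varphi=p\varphi\nabla$ reads
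\begin{equation}\label{compat}
\alpha^{-1}\partial\alpha=p\,\sigma(\omega)-\omega.
\end{equation}

\emph{Step 1. There is $c\in\cA$ such that}
\begin{equation}\label{eq-c}
\sigma(\delta c)-\delta c=-\beta(\alpha^{-1}\delta\alpha),\qquad\partial(\delta c)=-\beta(\delta\omega).
\end{equation}
The $\varphi$-module $\iota^{-1}(\wt L)$ is defined over $K_0$. Let $z_0\in\wt L$ be the image under $\iota$ of a generator defined over $K_0$. Then $\varphi z_0=\alpha_0z_0$ with $\alpha_0\in(Z\otimes K_0)^\times$. For $\gamma\in\Gamma$ we have $\gamma(z_0)=\chi(\gamma)z_0$, where $\chi(\gamma)\in Z^\times$ is the determinant of $\Ad\rho(\gamma)$ on $\wt S$ over $Z\otimes\Et$. Write $z_0=\eta z$. Then
\[
\sigma(\eta)=\alpha_0\alpha^{-1}\eta,\qquad\gamma(\eta)=\chi(\gamma)\eta.
\]
So $\eta$ is a fixed generator, over $Z\otimes\Et$, of the $\varphi$-module $(Z\otimes\cE,\ \alpha\alpha_0^{-1}\sigma)$. This module thus has slope $0$, and $\eta\in Z\otimes\Enr$ by \cite{Fo}. After multiplying $z_0$ by an element of $(Z\otimes K_0)^\times$, we may assume that $\eta$ is an integral unit.

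Choose $m\geq1$ with $\chi^m\equiv1\pmod p$. The reduction of $\eta^m$ modulo $p$ is $\Gamma$-invariant, so it lies in $\cO_Z\otimes K$, where $\cO_Z$ is the maximal order of $Z$. Lift it to $f\in\cO_Z\otimes W[[t]][1/t]$. Then $f$ is a unit of $Z\otimes\Ed$, and $\eta^m/f\equiv1\pmod p$. Put
\[
c=m^{-1}\beta\bigl(\log(\eta^m/f)\bigr)\in\Enr.
\]
The map $\gamma\mapsto\gamma(c)-c=m^{-1}\beta(\log\chi(\gamma)^m)$ comes from a continuous homomorphism $\rho(\Gamma)\ra\Q_p$ whose differential is $a|_{\fh}=0$. It has finite image, so it is zero. Thus $c\in\cE$. Moreover,
\begin{equation}\label{eq-log}
\sigma c-c=m^{-1}\beta\bigl(\log(\alpha_0^m\alpha^{-m}f/\sigma(f))\bigr).
\end{equation}
The argument of the logarithm lies in $Z\otimes\cA$ and is congruent to $1$ modulo $p$. The statements on logarithms in \ref{lemma-field} and \ref{prop-delta} hold for $Z\otimes\cA$ with the same proofs, using the maximum of the seminorms of the coordinates in a $\Z_p$-basis of $\cO_Z$. So $c\in\cA$ by \ref{lemma-field}(ii). Applying $\delta$ to \eqref{eq-log} gives the first equation of \eqref{eq-c}.

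Applying $\partial$ to \eqref{eq-log} and using \eqref{compat}, we find that
\[
\varepsilon=\partial c+\beta(\omega)+m^{-1}\beta(f^{-1}\partial f)
\]
satisfies $\varepsilon=p\,\sigma(\varepsilon)$. Hence $\varepsilon=0$, and $\delta\varepsilon=0$ is the second equation of \eqref{eq-c}.

\smallskip
\emph{Step 2. Construction of an isoclinic subobject.} The module $P_\cE\otimes_{Z\otimes\cE}L^{-1}$ contains $L\otimes L^{-1}=Z\otimes\cE$. Let $Q$ be its quotient by $\Ker(\beta)\otimes\cE$. The image of $Z\otimes\cE$ in $Q$ is a line $\cE e$, where $e$ is the class of an element of $Z$ on which $\beta$ is $1$. We have $\varphi e=e$ and $\nabla e=0$. The action of $\fg$ on $P$ defines a morphism of $(\varphi,\nabla)$-modules
\[
\pi\colon\fg_\cE\ra Q,\qquad\pi(x)=xz\otimes z^{-1}.
\]
By construction,
\begin{equation}\label{eq-pi}
\pi^{-1}(\cE e)=\fp,\qquad\pi(x)=a(x)e\quad\text{for }x\in\fp.
\end{equation}
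As $a\neq0$, the image of $\pi$ contains $e$.

The derivation $\delta$ extends to a map $P\otimes\cA\ra\cT\otimes_\cE P_\cE$, which commutes with $\varphi$ and $\nabla$. Hence
\[
\varphi(\delta z)=\alpha\,\delta z+(\delta\alpha)z,\qquad\nabla(\delta z)=\omega\,\delta z+(\delta\omega)z.
\]
By \eqref{eq-c}, the element
\[
w=\delta z\otimes z^{-1}+\delta c\otimes e\ \in\ \cT\otimes_\cE Q
\]
is fixed by $\varphi$ and killed by $\nabla$.

We claim that $w$ is a non-zero element of $\cT\otimes\pi(\fg_\cE)$. The family $(S_{ij})_{(i,j)\in J}$ is an $\cA$-point of the $\Ed$-variety of flags of right ideals of the algebras $\cB_i$ having the given ranks. This variety is a form of a product of partial flag varieties, so its tangent space at our point, over $\cE$, is $\fg_\cE/\fp$. Let $\ell\colon\cT\ra\cE$ be a linear form. Then $\ell\circ\delta\colon\cA\ra\cE$ is a derivation over $\Ed$. It defines a tangent vector, represented by some $x\in\fg_\cE$, and
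\[
(\ell\otimes1)(w)\equiv\pi(x)\pmod{\cE e}.
\]
Since $\ell$ is arbitrary, $w\in\cT\otimes\pi(\fg_\cE)$. If $w$ were zero, all these tangent vectors would vanish. Then $\delta$ would kill the ratios of the Pl\"ucker coordinates of $S$, and $S$ would be defined over $\cA_\lambda^\circ$. This contradicts the choice of $\lambda$, and the claim is proved.

By \ref{lemma-pure}, the image of $\pi$ contains a non-zero subobject $Q'$ which is isoclinic of slope $\lambda>0$.

\smallskip
\emph{Step 3. The contradiction.} Choose $y\in\wt\fg_\lambda$ with $0\neq\pi(y)\in\wt{Q'}$. Since $\cE e$ has slope $0$, we have $y\notin\wt\fp$. Let $x\in\wt\fg_\kappa$ with $\kappa<0$. By \ref{prop-parabolic}(ii) applied to $\pi^{-1}(Q')$, the element $\pi([x,y])$ lies in $\wt{Q'}$. It also lies in $\wt Q_{\lambda+\kappa}$, so it is zero. In view of \eqref{eq-pi},
\begin{equation}\label{eq-final}
[x,y]\in\fp\otimes\Omega\quad\text{and}\quad a([x,y])=0\qquad\text{for all }x\in\fg_{<0}\otimes\Omega.
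\end{equation}

We use the notations of \ref{flags}. The operator $y$ strictly raises the upper index. Since $y\notin\wt\fp$, there are $(i,j)\in J$, a factor $V=V_{i\tau}$ and indices $l\leq j<l'$ such that the block $y'\colon V^l\ra V^{l'}$ of $y$ is non-zero. In each case below, $x$ is extended by zero on all other summands.

If $l'>j+1$, take $x\colon V^{l'}\ra V^{j+1}$ with $xy'\neq0$. Then $[x,y]$ maps $V^l$ non-trivially to $V^{j+1}$. If $l<j$, take $x\colon V^j\ra V^l$ with $y'x\neq0$. Then $[x,y]$ has a non-zero block $V^j\ra V^{l'}$. In both cases $[x,y]$ does not preserve $V^{\leq j}$, contrary to \eqref{eq-final}.

So $(l,l')=(j,j+1)$. Take $x\colon V^{j+1}\ra V^j$ with $\tr(xy')\neq0$. The only non-zero diagonal blocks of $[x,y]$ are $xy'$ on $V^j$ and $-y'x$ on $V^{j+1}$. By \eqref{trace},
\[
a([x,y])=n_i\,\tau(b_{ij})\tr(xy')\neq0.
\]
This contradicts \eqref{eq-final}, and Lemma \ref{lemma-key} is proved.\qed

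\begin{rem}\label{rem-example}
The case $r=2$ occurs. Take one-dimensional formal groups $X_1$ and $X_2$ over $k[[t]]$ of heights $3$ and $4$, whose generic fibres have connected parts of heights $2$ and $3$. Let $\Lambda_0$ be the tensor product of their contravariant Dieudonn\'e modules over $W[[t]]$. It has rank $12$, special slope $7/12$, and generic slopes $0,\frac13,\frac12,\frac56$.

Let $\Lambda_n$ be the span of $\varphi^n\Lambda_0$, and put $\Lambda=\bigcap_{n\geq0}p^{-n}\Lambda_n$. Since the generic slopes are less than $1$, we have $\Lambda\supset p^c\Lambda_0$ for some $c$. The module $\Lambda$ is reflexive, hence free, and it is stable under the connection. The span of $\varphi\Lambda$ is $\bigcap_np^{-n}\Lambda_{n+1}$, which lies between $p\Lambda$ and $\Lambda$. By the equivalence of \cite{dJ1}, $\Lambda$ is the Dieudonn\'e module of a Barsotti-Tate group $X$ over $k[[t]]$. Its special fibre is simple up to isogeny.

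Here $M=M_1\otimes M_2$, and $\fg$ normalizes $\End(M_1^\dagger)\otimes1$. So $\fg$ lies in $\mathfrak{sl}(M_1^\dagger)\oplus\mathfrak{sl}(M_2^\dagger)$. It projects non-trivially to the first summand, because $\nu-\mu$ does. If $r=1$, the four slopes would force $n_1\geq4$, and $\mathfrak{sl}_{n_1}$ has no non-zero homomorphism to $\mathfrak{sl}_3$. As the degree of $\Delta$ divides $12$, we get $r=2$. Thus the additional hypothesis in Theorem \ref{thm-general} cannot be dropped.
\end{rem}

\section{End of the Proof of Theorems \ref{thm-main} and \ref{thm-general}}

We return to an arbitrary ring $R$ as in \ref{setup}, with maximal ideal $\fm$.

\begin{lemma}\label{lemma-trait}
There are an algebraically closed field $k'$ and an injective local homomorphism $\psi\colon R\ra k'[[t]]$. For any such $\psi$, the pull-back $X'$ of $X$ satisfies $\End(X')=\End(X)$.
\end{lemma}

\begin{proof}
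The existence is clear if $R=k$. Otherwise $R$ is dominated by a discrete valuation ring of $K$ [EGA II 7.1.7]. We complete this ring and extend its residue field.

Both endomorphism rings embed into $\End(X_k)=\End(X_{k'})$. Let $f\in\End(X')$. After adding an integer, we may assume that its special fibre $f_0$ is an isogeny. For each $n$, it lifts uniquely to a quasi-isogeny of $X$ over $R/\fm^n$. The condition that this lift be an isogeny is represented by a closed subscheme \cite[Proposition 2.9]{RZ}. These subschemes are compatible as $n$ varies, so they are defined by one ideal $I\subset R$.

Since $f_0$ lifts to $X'$, we have $\psi(I)\subset(t^n)$ for all $n$. Hence $I=0$. So $f_0$ lifts to every $R/\fm^n$, and therefore to $R$ \cite[2.4.4]{dJ1}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-general}} Take $X'$ as in the lemma. It has the same algebras $D$ and $\Delta$ as $X$, so it is anisotropic. In particular $D$ is simple, by \ref{prop-structure}. Since $\psi$ is injective, it extends to an embedding of $\Kb$ into an algebraic closure of $k'((t))$. So $X'$ has the same generic slopes and the same group $H$ as $X$, and its monodromy group is contained in $\rho(\Gamma)$. This subgroup is open in $H$ by Theorem \ref{thm-trait}. On the other hand, $\rho(\Gamma)\subset H$ by \ref{lemma-det}.\qed

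\subsection{Proof of Theorem \ref{thm-main} and Corollary \ref{cor-coprime}} Let $X$ be connected of dimension one, and let $g,h$ be as in \ref{cor-coprime}. The algebra $\End^0(X_k)$ is a central division algebra of degree $h$ over $\Q_p$, so $X$ is anisotropic. The connected part of $X_{\Kb}$ is isoclinic, so $X_K$ has at most two slopes. By Theorem \ref{thm-general}, $\rho(\Gamma)$ is open in $H$.

On the scalars $E^\times$ acting on the connected part of $X_{\Kb}$, the map $\det_E$ is a positive power, so it is open. Hence the projection $H\ra\Aut_D(V_p(X))$ is open. This proves Theorem \ref{thm-main}.

Finally, a subfield of $D$ containing $\Q_p$ acts on $X_k$ and on the connected part of $X_{\Kb}$. It thus embeds into central division algebras over $\Q_p$ of degrees $h$ and $g$, and its degree divides both. If $g$ and $h$ are coprime, then $D=\Q_p$, and the corollary follows.\qed

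\end{document}
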